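\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{proposition}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{example}[theo]{Example}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}_\Lambda}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Cyclic vectors in Korenblum type spaces with an arbitrary majorant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the cyclic vectors of the Korenblum type space $\A^{-\infty}$ for every non-increasing unbounded majorant $\Lambda$, with no restriction on its growth or regularity. We also describe the cyclic singular inner functions in all radially weighted Bergman spaces. For $\Lambda(t)=t^{-\alpha}$, $0<\alpha<1$, a singular inner function fails to be cyclic exactly when it has a non-constant inner divisor with derivative in $H^{\alpha/(1+\alpha)}$.
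\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a topological vector space of analytic functions in the unit disk $\DD$, on which multiplication by $z$ acts continuously. A function $f\in X$ is \emph{cyclic} if its polynomial multiples are dense in $X$. The model result, due to Korenblum \cite{K} and Roberts \cite{R}, concerns the singular inner functions
$$
S_\mu(z)=\exp\Bigl(-\int_\TT\frac{\xi+z}{\xi-z}\,d\mu(\xi)\Bigr).
$$
It says that $S_\mu$ is cyclic in the Bergman space if and only if $\mu$ vanishes on the $\Lambda$-Carleson sets for $\Lambda(t)=\log(e/t)$. Here a closed set $F$ of the unit circle $\TT$ is \emph{$\Lambda$-Carleson} if $m(F)=0$ and $\sum m(I_n)\Lambda(m(I_n))<\infty$, where $m$ is normalized Lebesgue measure and the $I_n$ are the components of $\TT\setminus F$.

In this paper a \emph{majorant} is any non-increasing function $\Lambda:(0,1]\to(0,\infty)$ with $\Lambda(0):=\Lambda(0^+)=\infty$. For $c>0$, let $\A^{-c}$ be the Banach space of analytic functions in $\DD$ with finite norm $\sup|f(z)|e^{-c\Lambda(1-|z|)}$. The union $\A^{-\infty}=\bigcup_c\A^{-c}$ carries the locally convex inductive limit topology.

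Hanine \cite{H} extended Korenblum's premeasures to these spaces. He proved that a zero-free function is cyclic if and only if its premeasure has no singular part on the $\Lambda$-Carleson sets. His majorants satisfy several convexity and monotonicity conditions, together with
\begin{equation}\label{square}
\Lambda(t^2)\le C\Lambda(t),
\end{equation}
and one of two further conditions, (C1) or (C2), which place $\Lambda$ below or above $\log(1/t)$. For functions of the Nevanlinna class, Limani \cite{L} dispensed with (C1) and (C2), but kept \eqref{square}. Bergqvist, Limani and Malman \cite{BLM} showed, for the same class, that vanishing on $\Lambda$-Carleson sets remains sufficient when $\Lambda$ is doubling and $\int_0^x\Lambda\le Cx\Lambda(x)$.

For large majorants the relevant condition is
\begin{equation}\label{BN}
\int_0^1\sqrt{\Lambda(t)/t}\,dt=\infty.
\end{equation}
Beurling \cite{B} and Nikolskii \cite{N} derived from it the cyclicity of zero-free functions, under convexity assumptions; see also \cite{EKS}. Borichev, El-Fallah and Hanine \cite{BEH} removed these assumptions for the singular inner function with one point mass. For general bounded functions this was left open, as pointed out in \cite{BLM}. Between \eqref{square} and \eqref{BN}, for instance when $\Lambda(t)=t^{-\alpha}$ with $0<\alpha<1$, we know of no earlier characterization, even for singular inner functions.

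We solve the problem for all majorants and all functions. The $\Lambda$-Carleson sets are replaced by a class of \emph{$\Lambda$-small} sets (Definition~\ref{small}). Our main result, Theorem~\ref{main}, says that $f\in\A^{-\infty}$ is cyclic if and only if it has no zeros and
\begin{equation}\label{crit}
\lim_{r\to1}\int_{E^{1-r}}\log|f(r\zeta)|\,dm(\zeta)=0\qquad\text{for every $\Lambda$-small set }E,
\end{equation}
where $E^\delta=\{\zeta\in\TT:\dist(\zeta,E)\le\delta\}$. Under \eqref{square} the two classes of sets coincide, while \eqref{BN} means that no non-empty set is $\Lambda$-small.

Section 2 is devoted to $\Lambda$-small sets. In Section 3 we estimate the negative part of a harmonic function of restricted growth near such sets. Section 4 contains the main theorem, its consequences for bounded functions, Bergman spaces and premeasures, and two examples.

Several of our tools have earlier sources. Non-cyclicity is detected by passing to a subdomain of $\DD$, as in \cite{BBC,BEH}, and multipliers are obtained from an extremal subharmonic function, as in the work of Koosis \cite{Koo}. The main new step is Lemma~\ref{layers}, which builds $\Lambda$-small sets out of an arbitrary stopping time for Brownian motion.

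\medskip
\noindent\emph{Notation.} We put $\ell(z)=\log(1/|z|)$ and $u_t(\zeta)=u(e^{-t}\zeta)$, $\zeta\in\TT$, and we write $u^\pm=\max(\pm u,0)$. The Poisson kernel is $P(z,\xi)=(1-|z|^2)/|\xi-z|^2$, and $P_t(\zeta)=P(e^{-t},\zeta)$, so that $P_t*P_s=P_{t+s}$. We set $I(\xi,d)=\{\xi\}^d$ and $s_k=2^{-k}$. A \emph{weight} is a positive non-increasing function on $(0,\infty)$, extended to $0$ and $\infty$ by its limits; unbounded weights are also regarded as majorants. Unspecified positive constants $c,C$ may change from line to line.

\section{$\Lambda$-small sets}

Given a Borel function $y:\TT\to[0,1]$, we put
$$
J_y(\xi)=\int_\TT\frac{y(\zeta)}{|\zeta-\xi|^2}\,dm(\zeta),\qquad \xi\in\TT.
$$
By Fatou's lemma, the sets $\{J_y\le A\}$ are closed.

\begin{defi}\label{small}
A closed set $E\subset\TT$ is $\Lambda$-small if there is a Borel function $y:\TT\to[0,1]$ such that
$$
\int_\TT\Lambda(y)\,dm<\infty\qquad\text{and}\qquad\sup_E J_y<\infty.
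$$
\end{defi}

One may think of the region $\{r\zeta:1-r>y(\zeta)\}$. The first condition makes $\Lambda$ integrable along its boundary. The second is of the type that guarantees an angular derivative at the points of $E$; compare \cite{BEH,IN}. Replacing $y$ by $\min(2y,1)$, we see that the class of small sets does not change if $\Lambda(t)$ is replaced by $\Lambda(t/2)$.

We use two constructions. For a Borel set $W\subset\TT$ and $K\ge2$, let $W(K)$ be the union of the open arcs $I$, including $\TT$, such that $m(I\cap W)\ge m(I)/K$. By the maximal theorem,
\begin{equation}\label{max}
m(W(K))\le CK\,m(W).
\end{equation}
Suppose that $0<d\le1$ and that $W$ contains at least half of $I(\xi,d)$ in measure. Then $W(K)$ contains the concentric arc which is $K/2$ times longer, or the whole circle. Hence
\begin{equation}\label{wide}
I(\xi,cKd)\subset W(K),\qquad \int_{\TT\setminus W(K)}\frac{dm(\zeta)}{|\zeta-\xi|^2}\le\frac{C}{Kd}.
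\end{equation}
The constants in \eqref{max} and \eqref{wide} are absolute.

Next, with Borel sets $V_0,V_1,\ldots$ we associate the function $y$ defined by $y(\zeta)=s_k$, where $k$ is the first index such that $\zeta\notin V_k$, and $y(\zeta)=0$ if there is none. For every weight or majorant $\lambda$,
\begin{equation}\label{Vy}
\begin{gathered}
\int_\TT\lambda(y)\,dm\le\lambda(1)+\sum_{k\ge0}\bigl(\lambda(s_{k+1})-\lambda(s_k)\bigr)m(V_k),\\
J_y(\xi)\le\sum_{k\ge0}s_k\int_{\TT\setminus V_k}\frac{dm(\zeta)}{|\zeta-\xi|^2}.
\end{gathered}
\end{equation}

\begin{lem}\label{basic}
Let $E$ be a non-empty $\Lambda$-small set.
\begin{enumerate}
\item[(a)] The function $y$ in Definition~\ref{small} can be chosen with $\sup_EJ_y$ as small as we please.
\item[(b)] For every $K\ge1$ we have $\Lambda(t)\,m(E^{Kt})\to0$ as $t\to0$. Moreover, $\Lambda(\min\{1,\dist(\cdot,E)\})$ is integrable.
\end{enumerate}
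\end{lem}

\begin{proof}
Let $J_y\le A$ on $E$, and let $W_t=\{y\le t\}$. For $\xi\in E$ put
$$
a_t=\int_{\{y>t\}}\frac{dm(\zeta)}{|\zeta-\xi|^2}.
$$
Since $m(I(\xi,d)\setminus W_t)\le d^2a_t$, the set $W_t$ contains half of $I(\xi,d)$ for $d=c/(1+a_t)$.

(a) We have $\sum_k s_ka_{s_{k+1}}\le4A$. Let $\tilde y$ be associated with the sets $V_k=W_{s_{k+1}}(K)$. By \eqref{max}--\eqref{Vy},
$$
\sup_EJ_{\tilde y}\le\frac{C(1+A)}K,\qquad \int_\TT\Lambda(\tilde y)\,dm\le\Lambda(1)+CK\int_\TT\Lambda(y)\,dm.
$$

(b) Since $a_t\le A/t$, \eqref{wide} gives $E^{Kt}\subset W_t(K')$ for $t\le1$, with $K'$ depending only on $A$ and $K$. Thus $m(E^{Kt})\le CK'm(W_t)$, and both assertions follow from the integrability of $\Lambda(y)$.
\end{proof}

\begin{proposition}\label{carleson}
Every non-empty $\Lambda$-small set is $\Lambda$-Carleson. The converse holds if
\begin{equation}\label{loglog}
\Lambda\bigl(t/\log(e/t)\bigr)\le C\Lambda(t),\qquad 0<t\le1,
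\end{equation}
and in particular under \eqref{square}.
\end{proposition}

\begin{proof}
The first statement follows from Lemma~\ref{basic}(b). Assume \eqref{loglog}. Then $\Lambda(t/(2C))\le C\Lambda(t)$ for small $t$, and hence $\int_0^x\Lambda\le2Cx\Lambda(x)$ for small $x$. If $F$ is $\Lambda$-Carleson and $d=\min\{1,\dist(\cdot,F)\}$, it follows that $\Lambda(d)$ is integrable. Put $y=d/\log^2(e/d)$. Two applications of \eqref{loglog} give $\Lambda(y)\le C^2\Lambda(d)$. Finally, $J_y$ is bounded on $F$, because $\int_0^1x^{-1}\log^{-2}(e/x)\,dx<\infty$.
\end{proof}

To describe the measures which charge $\Lambda$-small sets, we introduce
$$
\Lambda^*(s)=\inf_{0<t\le1}\bigl(\Lambda(t)+st\bigr),\qquad D_\nu(\zeta)=2\int_\TT\frac{d\nu(\xi)}{|\zeta-\xi|^2}.
$$
The function $\Lambda^*$ is increasing and concave, and $\Lambda^*(\infty)=\infty$. For singular $\nu$, $D_\nu$ is the modulus $|S_\nu'|$ of the angular derivative of $S_\nu$, taken to be infinite where the derivative does not exist \cite{AC}.

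\begin{proposition}\label{measures}
{\rm(a)} A finite positive measure $\mu$ charges some $\Lambda$-small set if and only if $\int_\TT\Lambda^*(D_\nu)\,dm<\infty$ for some non-zero measure $\nu$ with $0\le\nu\le\mu$.

{\rm(b)} Non-empty $\Lambda$-small sets exist if and only if \eqref{BN} fails.
\end{proposition}

\begin{proof}
(a) By Fubini's theorem, $\int yD_\nu\,dm=2\int J_y\,d\nu$. If $E$ is small and $\mu(E)>0$, then $\nu=\mu|E$ works, since $\Lambda^*(D_\nu)\le\Lambda(y)+yD_\nu$. Conversely, the infimum defining $\Lambda^*$ may be taken over rational $t$. Given $\nu$, we can therefore choose a Borel function $y$ with $\Lambda(y)+yD_\nu\le\Lambda^*(D_\nu)+1$ a.e. Then $J_y<\infty$ $\nu$-a.e., and $\nu$ charges one of the small sets $\{J_y\le A\}$.

(b) Non-empty small sets exist if and only if $\{1\}$ is small. By (a), this means that $\int_0^1\Lambda^*(x^{-2})\,dx<\infty$. Put $g(x)=\sup_{0<t\le1}\min\{\Lambda(t),tx^{-2}\}$. Then
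$$
g(x)\le\Lambda^*(x^{-2})\le3g(x)+\Lambda(1).
$$
The first inequality follows from monotonicity. For the second, take $t=\min\{1,2x^2g(x)\}$ in the definition of $\Lambda^*$. If $t(a)$ is the length of the interval $\{\Lambda>a\}$, then the set $\{g>a\}$ has length $\sqrt{t(a)/a}$. Therefore
$$
\int_0^\infty g(x)\,dx=\frac12\iint_{0<a<\Lambda(t)}\frac{dt\,da}{\sqrt{ta}}=\int_0^1\sqrt{\frac{\Lambda(t)}t}\,dt.
$$
It remains to note that $\int_1^\infty g\le1$.
\end{proof}

\section{Harmonic functions and stopping times}

We begin with a Jensen type inequality.

\begin{lem}\label{jensen}
There are absolute constants $c_0,C>0$ with the following property. Let $\lambda$ be a weight, and let $u\not\equiv-\infty$ be subharmonic in $\DD$, with $\int_\TT e^{u_t}dm\le e^{\lambda(t)}$ for all $t>0$. Let $y:\TT\to[0,1]$ be a Borel function, and let $F=\{J_y\le c_0\}$. If $0<t\le1$ and $s=2^{-n}t$ with $n\ge1$, then
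$$
\frac12\int_{F^s}u_s^-\,dm\le\int_{\{y\le t/2\}}\bigl[2\lambda(\max\{y,s\})-u_t\bigr]\,dm+Ce^{-\lambda(t)}.
$$
\end{lem}

\begin{proof}
Put $t_k=2^{-k}t$ and $V_k=\{y\le t_{k+1}\}$. Define
$$
\chi_0=1,\qquad \chi_{k+1}=P_{t_{k+1}}*(1_{V_k}\chi_k),\qquad \kappa_k=1_{\TT\setminus V_k}\chi_k\qquad(0\le k<n),
$$
and $\kappa_n=\chi_n$. By induction,
\begin{equation}\label{partition}
\chi_l+\sum_{0\le k<l}P_{t_k-t_l}*\kappa_k=1,\qquad l\le n.
\end{equation}
If $\xi\in F$, $|\zeta-\xi|\le s$ and $k<n$, then $P_{t_k-s}(\zeta\bar\eta)\le Ct_k|\eta-\xi|^{-2}$ for all $\eta\in\TT$. Since $\sum_kt_k1_{\TT\setminus V_k}\le4y$, we get $1-\chi_n(\zeta)\le CJ_y(\xi)$. Thus $\chi_n\ge1/2$ on $F^s$ if $c_0$ is small.

Subharmonicity gives $\int_{V_k}u_{t_k}\chi_k\,dm\le\int u_{t_{k+1}}\chi_{k+1}\,dm$. Consequently $\int_{V_0}u_t\,dm\le\sum_{k=1}^n\int u_{t_k}\kappa_k\,dm$, and so
$$
\frac12\int_{F^s}u_s^-\,dm\le\sum_{k=1}^n\int_\TT u^+_{t_k}\kappa_k\,dm-\int_{V_0}u_t\,dm.
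$$
We estimate the sum by means of $u_{t_k}^+\le2\lambda(t_k)+e^{u_{t_k}-2\lambda(t_k)}$. Since $\sum_{k>j}\int\kappa_k\,dm\le m(V_j)$, summation by parts gives
\begin{align*}
\sum_{k=1}^n\lambda(t_k)\int\kappa_k\,dm&\le\lambda(t)m(V_0)+\sum_{j<n}\bigl(\lambda(t_{j+1})-\lambda(t_j)\bigr)m(V_j)\\
&\le\int_{V_0}\lambda(\max\{y,s\})\,dm.
\end{align*}
By \eqref{partition} and the subharmonicity of $e^u$, we have $\sum_{k\le l}\int e^{u_{t_k}}\kappa_k\,dm\le e^{\lambda(t_l)}$. Hence the indices $k$ with $j\le\lambda(t_k)<j+1$ contribute at most $e^{1-j}$ to $\sum_k\int e^{u_{t_k}-2\lambda(t_k)}\kappa_k\,dm$. Summing over the integers $j>\lambda(t)-1$ completes the proof.
\end{proof}

Let $X$ be planar Brownian motion started at $0$. Let $T_t$ be the first time at which $\ell(X)=t$, so that $T_0$ is the exit time from $\DD$. Given a stopping time $\tau\le T_0$, we put
$$
\psi_t(\xi)=\EE\bigl[P(X_{T_t},\xi);\,T_t\le\tau\bigr],\qquad \theta=\inf_{t>0}\psi_t .
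$$
The functions $\psi_t$ are continuous, $0\le\psi_t\le1$, and by optional stopping
\begin{equation}\label{drop}
\psi_t(\xi)-\psi_s(\xi)=\EE\bigl[P(X_\tau,\xi);\,T_t\le\tau<T_s\bigr],\qquad 0<s<t.
\end{equation}
The measure $\psi_t\,dm$ is the distribution of $X_{T_0}$ on the event $\{T_t\le\tau\}$. Hence $\theta\,dm$ is its distribution on $\{\tau=T_0\}$. Between $T_t$ and $T_0$ the process $\ell(X)$ is a non-negative supermartingale. Therefore
\begin{equation}\label{super}
\EE[\ell(X_\tau)\mid\mathcal F_{T_t}]\le t\quad\text{on }\{T_t\le\tau\},
\end{equation}
and Chebyshev's inequality yields
\begin{equation}\label{mass}
\int_\TT\psi_t\,dm=\PP(T_t\le\tau)\le2\,\PP(\ell(X_\tau)\le2t).
\end{equation}

\begin{lem}\label{layers}
For every stopping time $\tau\le T_0$ there are Borel functions $y_j:\TT\to[0,1]$, $j\ge0$, such that $J_{y_j}\le c_0$ on $\{\theta>2^{-j-1}\}$ and, for every weight $\lambda$ and every integer $N\ge0$,
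$$
\sum_{j\ge N}2^{-j}\int_\TT\lambda(y_j)\,dm\le C2^{-N}\lambda(1)+C\int_0^\infty\min\bigl\{2^{-N},\,\PP\bigl(\lambda(\ell(X_\tau))>x\bigr)\bigr\}\,dx .
$$
The constant $C$ is absolute.
\end{lem}

\begin{proof}
For $z\in\DD$, $0<d\le1$ and $I=I(\xi,d)$ we have
\begin{equation}\label{kernel}
\frac1{m(I)}\int_I|P(z,\zeta)-P(z,\xi)|\,dm(\zeta)\le\frac{Cd}{1-|z|}\,P(z,\xi).
\end{equation}
Indeed, if $|z-\xi|\ge2d$, the integrand is at most $Cd\,P(z,\xi)/|z-\xi|$. Otherwise the right-hand side dominates both $1/m(I)$ and $P(z,\xi)$.

Write $\psi^k=\psi_{s_k}$ and $W_{k,i}=\{\psi^k>2^{-i-2}\}$. Fix $j$ and a point $\xi$ with $\theta(\xi)>2^{-j-1}$. For each $k$, define $i=i(k)\in\{0,\dots,j\}$ by $2^{-i-1}<\psi^k(\xi)\le2^{-i}$, and let $l$ be the least index with $i(l)=i$. Then
$$
\psi^k=\psi^l-\sum_{l<n\le k}(\psi^{n-1}-\psi^n).
$$
Here $\psi^l$ is an integral of kernels $P(z,\cdot)$ against a positive measure on $\{\ell=s_l\}$. By \eqref{drop}, $\psi^{n-1}-\psi^n$ is such an integral over $\{\ell>s_n\}$. Thus \eqref{kernel} shows that the mean of $|\psi^k-\psi^k(\xi)|$ over $I(\xi,d)$ is at most $Cd\,2^{-i}a_k$, where
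$$
a_k=2^l+2^i\sum_{l<n\le k}2^n\bigl(\psi^{n-1}(\xi)-\psi^n(\xi)\bigr).
$$
Consequently $W_{k,i(k)}$ contains half of $I(\xi,c/a_k)$. While $i(k)$ stays equal to $i$, the sequence $\psi^k(\xi)$ decreases by at most $2^{-i-1}$. Hence
\begin{equation}\label{three}
\sum_{k:\,i(k)=i}s_ka_k\le3,\qquad 0\le i\le j.
\end{equation}

Let $y_j$ be associated with the sets
$$
V_k^j=\bigcup_{i=0}^jW_{k+2,i}\bigl(K(j-i+1)^2\bigr),\qquad k\ge0,
$$
which do not depend on $\xi$. By \eqref{wide}, \eqref{Vy} and \eqref{three},
$$
J_{y_j}(\xi)\le\sum_k\frac{Cs_ka_{k+2}}{K\,(j-i(k+2)+1)^2}\le\frac CK .
$$
We fix the absolute constant $K$ so that this is at most $c_0$. By \eqref{max} and \eqref{mass},
$$
\sum_{j\ge0}2^{-j}m(V_k^j)\le C\sum_{i\ge0}2^{-i}m(W_{k+2,i})\le C\int_\TT\psi^{k+2}\,dm\le C\,\PP(\ell(X_\tau)\le s_{k+1}).
$$
Trivially, $\sum_{j\ge N}2^{-j}m(V_k^j)\le2^{1-N}$. Finally, if $\lambda(s_k)\le x<\lambda(s_{k+1})$, then $\ell(X_\tau)\le s_{k+1}$ implies $\lambda(\ell(X_\tau))>x$. The required estimate now follows from \eqref{Vy}.
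\end{proof}

The next result says that if a harmonic function keeps some negative mass along the paths which are not stopped, then this mass is visible on a small set.

\begin{theo}\label{defect}
Let $\lambda$ be an unbounded convex weight, and let $h\le\lambda(\ell)$ be harmonic in $\DD$. Let $\tau$ be a stopping time such that $\tau<T_0$ a.s., $\EE\,\lambda(\ell(X_\tau))<\infty$, and
$$
\liminf_{s\to0}\EE\bigl[h^-(X_{T_s});\,T_s\le\tau\bigr]>\delta>0.
$$
Then there is a $\lambda$-small set $E$ such that
$$
\limsup_{r\to1}\int_{E^{1-r}}h(r\zeta)\,dm(\zeta)<0.
$$
\end{theo}

\begin{proof}
Put $Z=\lambda(\ell(X_\tau))$, $Z_s=\lambda(\ell(X_{\tau\wedge T_s}))$ and $\varepsilon(s)=\EE[Z;T_s\le\tau]$. Then $\varepsilon(s)\to0$ as $s\to0$. By \eqref{super} and Jensen's inequality,
\begin{equation}\label{tail}
\lambda(s)\,\PP(T_s\le\tau)\le\varepsilon(s).
\end{equation}
Let $\rho_s\,dm$ be the distribution of $e^sX_{T_s}$ on $\{T_s\le\tau\}$. Then $0\le\rho_s\le1$, $\psi_s=P_s*\rho_s$, and $\int h_s^-\rho_s\,dm\ge\delta$ for small $s$.

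\emph{Step 1: the set where $\rho_s$ is small carries little mass.}
Rescale the disk $e^{-s}\DD$ to $\DD$, and apply Lemma~\ref{layers} to the stopping time $\tau\wedge T_s$ and the weight $\lambda(s+\cdot)$. The corresponding function $\theta$ equals $\rho_s$ a.e. Apply Lemma~\ref{jensen} to $u(z)=h(e^{-s}z)$, to the resulting functions $y_j$, and with $t=1$. The integrand on its right-hand side is non-negative on all of $\TT$, and $u$ is continuous on $\overline\DD$. Letting $n\to\infty$, we get
$$
\int_{\{\rho_s>2^{-j-1}\}}h_s^-\,dm\le4\int_\TT\lambda(s+y_j)\,dm+2|h(0)|+C.
$$
Multiply by $2^{-j}$ and sum over $j\ge N$. By \eqref{tail}, with $\eta=2^{-N}$,
$$
\int_{\{\rho_s\le\eta\}}h_s^-\rho_s\,dm\le C\eta\bigl(1+\lambda(1)+|h(0)|\bigr)+C\int_0^\infty\min\{\eta,\PP(Z>x)\}\,dx+C\varepsilon(s).
$$
Since $Z$ is integrable, we can fix $N$ so that, for all small $s$,
\begin{equation}\label{bulk}
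\int_{\{\rho_s>\eta\}}h_s^-\rho_s\,dm\ge\delta/2.
\end{equation}

\emph{Step 2: the set $E$.}
Now let $\theta$ be the function attached to $\tau$ in $\DD$, and put $E=\{\theta\ge\eta\}$. This set is closed, and it is $\lambda$-small by Lemma~\ref{layers}. Fix a small $t>0$. By compactness there is $t'>0$ such that $\psi_{t'}<\eta$ on the closure of $\TT\setminus E^t$. For $s<t'$ we have $\rho_s\le P_{t'-s}*\rho_{t'}$, and the right-hand side tends to $\psi_{t'}$ uniformly as $s\to0$. Hence, for small $s$, the set $\{\rho_s>\eta\}$ lies in $E^t$ up to a null set.

\emph{Step 3: the mass near $E$.}
Choose $K\ge2$, depending only on $\eta$, such that $P_a*1_{\TT\setminus E^{Kt}}\le\eta/2$ on $E^t$ for $0<a\le t$. Consider the event
$$
A=\{T_t\le\tau,\ e^tX_{T_t}\in E^{Kt}\}.
$$
The distribution of $e^sX_{T_s}$ on $A\cap\{T_s\le\tau\}$ has density at least $\rho_s-P_{t-s}*1_{\TT\setminus E^{Kt}}$. For small $s$, this is at least $\rho_s/2$ on $\{\rho_s>\eta\}$. By optional stopping and \eqref{bulk},
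$$
-\int_{E^{Kt}}h_t^-\,dm\le\EE[h(X_{T_t});A]=\EE[h(X_{\tau\wedge T_s});A]\le\EE[Z_s;T_t\le\tau]-\delta/4.
$$
Letting $s\to0$ and using \eqref{tail}, we obtain $\int_{E^{Kt}}h_t^-\,dm\ge\delta/4-\varepsilon(t)$.

Finally, let $r=e^{-Kt}$. We have $\lambda(t)-h_{Kt}=P_{(K-1)t}*(\lambda(t)-h_t)$ and $\lambda(t)-h_t\ge h_t^-$. Moreover, $P_{(K-1)t}*1_{E^{1-r}}\ge c$ on $E^{Kt}$. Therefore
$$
\lambda(t)\,m(E^{1-r})-\int_{E^{1-r}}h(r\zeta)\,dm(\zeta)\ge c\bigl(\delta/4-\varepsilon(t)\bigr).
$$
By Lemma~\ref{basic}(b), the first term tends to $0$ as $t\to0$.
\end{proof}

\section{Cyclic vectors}

From now on $\Lambda$ is an arbitrary majorant and $\lambda(t)=\Lambda(1-e^{-t})$. Thus $\Lambda(1-|z|)=\lambda(\ell(z))$. Since $\Lambda(t)\le\lambda(t)\le\Lambda(t/2)$ for $t\le1$, the $\Lambda$-small sets and the $\lambda$-small sets are the same.

If $c'>c$, then a sequence which is bounded in $\A^{-c}$ and converges locally uniformly also converges in $\A^{-c'}$. Applying this to dilations, we see that every element of $\A^{-c}$ is a limit of polynomials in $\A^{-c'}$.

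\subsection{Construction of approximate inverses}

Let $\varphi$ be the greatest convex minorant of $\lambda$ on $(0,\infty)$. It is a weight. Comparison with the convex function $s\mapsto\lambda(2t)(1-s/(2t))^+$ gives
\begin{equation}\label{convex}
\lambda(2t)/2\le\varphi(t)\le\lambda(t).
\end{equation}
By the three circles theorem, $\log|f|\le a\lambda(\ell)+C$ implies $\log|f|\le a\varphi(\ell)+C$.

We need two auxiliary lemmas. The first is a familiar approximation by tangent lines (see \cite{AD}), and the second is a discretization of potentials in the manner of Totik \cite{T}.

\begin{lem}\label{lines}
There are numbers $1=t_1>t_2>\cdots\to0$ and $0<n_1\le n_2\le\cdots$ such that $n_k(t_k-t_{k+1})\ge c3^k$, and such that the function $\Phi(t)=\sum_kn_k(t_k-t)^+$ satisfies $\Phi\le\varphi\le3\Phi+\varphi(1)$.
\end{lem}

\begin{proof}
Given $t_k$, put $b_k=\varphi(t_k)/3$ and
$$
\sigma_k=\min_{0<t<t_k}\frac{\varphi(t)-b_k}{t_k-t},\qquad L_k(t)=b_k+\sigma_k(t_k-t).
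$$
Let the minimum be attained at $x_k$. The convex function $\varphi-3L_k$ vanishes at $t_k$, is negative at $x_k$, and tends to $\infty$ at $0$. Let $t_{k+1}$ be its zero in $(0,x_k)$. Then $L_k\le\varphi\le3L_k$ on $[t_{k+1},t_k]$, and
$$
b_{k+1}=L_k(t_{k+1})\ge L_k(x_k)=\varphi(x_k)\ge3b_k.
$$
In particular, $t_k\to0$ and $\sigma_k(t_k-t_{k+1})\ge2b_k$. Since $\varphi\ge3L_k$ on $(0,t_{k+1})$, we also have $\sigma_{k+1}\ge3\sigma_k$. Put $\sigma_0=0$ and $n_k=\sigma_k-\sigma_{k-1}\ge2\sigma_k/3$. Then $b_1+\Phi=L_k$ on $[t_{k+1},t_k]$, and the lemma follows.
\end{proof}

\begin{lem}\label{atoms}
Let $n\ge1$, let $n\le w\le3n$ on $\TT$, and suppose that $\int w\,dm$ is an integer. There is a monic polynomial $Q$, with all its zeros on $\TT$, such that
$$
e(z):=\log|Q(z)|-\int_\TT\log|z-\zeta|\,w(\zeta)\,dm(\zeta)\le\frac{C}{1+n\dist(z,\TT)},\qquad|z|\le3.
$$
The constant $C$ is absolute, and $e(0)=0$.
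\end{lem}

\begin{proof}
Divide $\TT$ into arcs $I$ with $\int_Iw\,dm=1$; their lengths are comparable to $1/n$. On each arc place one zero, at the barycenter of $w\,dm$ in the angular variable. The second derivative of $x\mapsto\log|z-e^{ix}|$ is $O(|z-e^{ix}|^{-2})$. By Taylor's formula, an arc with $\dist(z,I)\ge1/n$ contributes at most $C(n\dist(z,I))^{-2}$ to $e(z)$. These contributions add up to at most $C/(1+n\dist(z,\TT))$.

There are boundedly many other arcs, and none if $\dist(z,\TT)\ge1/n$. Each of them contributes at most $C$. Indeed, $n|z-\zeta|\le C$ on such an arc, while $\int_\TT\log^-(n|z-\zeta|)\,w\,dm\le C$.
\end{proof}

\begin{proposition}\label{inverse}
Let $f\in\A^{-a}$ be zero-free and satisfy \eqref{crit}. Then there are functions $g_N\in\A^{-24a}$ such that the sequence $fg_N$ is bounded in $\A^{-24a}$ and tends to $1$ locally uniformly.
\end{proposition}

\begin{proof}
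Let $h=\log|f|$. For a large integer $N$ put
$$
\phi(z)=6a\sum_{k\ge N}n_k\bigl(t_k-\ell(z)\bigr)^+ .
$$
This function is continuous and subharmonic, $0\le\phi\le6a\lambda(\ell)$, and $\phi=0$ on $\{\ell\ge t_N\}$. Its Riesz measure lives on the circles $\Gamma_k=\{\ell=t_k\}$, $k\ge N$, and has density $6an_k$ with respect to normalized length on $\Gamma_k$. By Lemma~\ref{lines}, $h\le\phi/2+B$ for some $B=B(N)>0$.

\emph{Step 1: an obstacle problem.}
For $M>0$, let $v_M$ be the largest subharmonic minorant of
$$
\Psi_M=\min\{\phi,\ h+\phi/2+M\}.
$$
It exists, and $v_M\ge h+\phi/2-B$. As usual, $v_M$ is continuous, and harmonic where $v_M<\Psi_M$. Indeed, its Poisson modification $v_M^D$ in a disk $D$ satisfies $v_M^D-\operatorname{osc}_D\Psi_M\le v_M$, which gives lower semicontinuity. Also $v_M^D\le\Psi_M$ if $D$ is a small disk centered at a point where $v_M<\Psi_M$.

The function $\phi-v_M$ is subharmonic. This is clear where $v_M<\Psi_M$. At the other points, $\phi-v_M$ coincides with its subharmonic minorant $\phi-\Psi_M=(\phi/2-h-M)^+$, and so satisfies the submean inequality.

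Let $v$ be the increasing limit of $v_M$ as $M\to\infty$. The function $\phi-v$ and the upper regularization of $v$ are subharmonic. Their sum equals $\phi$ a.e., and hence everywhere. It follows that $v$ is continuous. On a compact subset of $\Omega=\{v<\phi\}$ we have $v_M<\phi=\Psi_M$ for large $M$. Thus $v$ is harmonic in $\Omega$.

\emph{Step 2: $v(0)=0$.}
Otherwise $v(0)<0$ and $0\in\Omega$. Let $\tau$ be the exit time from $\Omega$. Then
$$
v(0)=\EE\,v(X_{\tau\wedge T_s})\ge h(0)-B+\tfrac12\,\EE\,\phi(X_{\tau\wedge T_s}),\qquad s>0.
$$
Hence $\tau<T_0$ a.s., and $\EE\,\phi(X_\tau)<\infty$ by Fatou's lemma. Since $v(X_\tau)=\phi(X_\tau)\ge0$ and $v\ge h-B$, we also have
$$
v(0)\ge-\EE\bigl[h^-(X_{T_s});\,T_s\le\tau\bigr]-B\,\PP(T_s\le\tau).
$$
The last term tends to $0$ with $s$. Thus Theorem~\ref{defect} applies, with the convex weight $\phi/2+B$ regarded as a function of $\ell$. By Lemma~\ref{lines} and \eqref{convex}, this weight is at least $a\lambda(2t)/2-C(N)$, so the resulting set $E$ is $\Lambda$-small. This contradicts \eqref{crit}.

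\emph{Step 3: passage to analytic functions.}
Fix $M$ such that $v_M(0)>-1/N$. Since $\phi-v_M$ is subharmonic, the Riesz measure of $v_M$ is dominated by that of $\phi$. As $N$ is large, $6an_k\ge1$ for $k\ge N$. We can therefore choose $\beta_k\in[6an_k,12an_k]$ so that the Riesz measure of
$$
\tilde v=v_M+\sum_{k\ge N}\beta_k(t_k-\ell)^+\le v_M+2\phi
$$
has integer mass on each $\Gamma_k$. Its density there lies between $6an_k$ and $18an_k$. Lemma~\ref{atoms}, rescaled to $\Gamma_k$, provides functions $e_k$ such that
$$
e_k(0)=0,\qquad e_k\le C\ \text{ in }\DD,\qquad e_k\le C3^{-k}\ \text{ on }\{\ell\ge t_{k-1}\}.
$$
For the last bound we used $n_k(t_{k-1}-t_k)\ge c3^k$. Here and below, $c$ and $C$ do not depend on $N$ or $M$.

By Harnack's inequality, the tails of $\sum_{k\ge N}e_k$ converge locally uniformly. On $\{\ell\ge t_{N-1}\}$ the sum is at most $C3^{-N}$. On $\{t_{j+1}\le\ell<t_j\}$, $j\ge N-1$, it is at most $C(j+3-N)$, whereas $\phi\ge c3^j$ there if $j>N$. Thus $\sum e_k\le\phi+C$ for large $N$.

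The Riesz measure of $\tilde v+\sum e_k$ is a locally finite sum of unit masses. Hence $\tilde v+\sum e_k=\log|G_N|$ for an analytic function $G_N$ with $G_N(0)>0$. From $\log|G_N|\le v_M+3\phi+C$ we get
$$
\log|G_N|\le4\phi+C,\qquad\log|G_N/f|\le4\phi+M+C.
$$
Furthermore, $G_N(0)\ge e^{-1/N}$, and $\log|G_N|\le C3^{-N}$ on the disks $\{\ell\ge t_{N-1}\}$, which exhaust $\DD$. By the maximum principle, $G_N\to1$ locally uniformly. It remains to put $g_N=G_N/f$.
\end{proof}

\subsection{The characterization}

The following lemma gives necessity, both in $\A^{-\infty}$ and in Bergman spaces.

\begin{lem}\label{necessary}
Let $f$ be analytic and zero-free in $\DD$, let $p>0$, and let $\lambda_1$ be an unbounded weight. Suppose that $Q_n$ are polynomials such that $Q_nf\to1$ locally uniformly and $\int_\TT|(Q_nf)_t|^p\,dm\le e^{\lambda_1(t)}$ for all $n$ and $t$. Then $\int_{E^s}\log^-|f_s|\,dm\to0$ as $s\to0$, for every $\lambda_1$-small set $E$.
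\end{lem}

\begin{proof}
By Lemma~\ref{basic}(a), choose $y$ with $\lambda_1(y)$ integrable and $J_y\le c_0$ on $E$. Let $u=p\log|Q_nf|$. Since $Q_n$ is bounded in $\DD$, we have $p\log^-|f|\le u^-+C_n$. Fix $b\in(0,1]$. For small $s$, choose $t\in(b/2,b]$ such that $t/s$ is a power of $2$. Lemma~\ref{jensen} gives
$$
\frac p2\int_{E^s}\log^-|f_s|\,dm\le C_n\,m(E^s)+2\int_{\{y\le b\}}\lambda_1(y)\,dm+\sup_{b/2\le\ell\le b}|u|+Ce^{-\lambda_1(b)}.
$$
Let $s\to0$, then $n\to\infty$, and then $b\to0$.
\end{proof}

\begin{theo}\label{main}
Let $\Lambda$ be an arbitrary majorant, and let $f\in\A^{-c}$. The following statements are equivalent.
\begin{enumerate}
\item The function $f$ is cyclic in $\A^{-\infty}$.
\item The function $f$ has no zeros in $\DD$ and satisfies \eqref{crit}.
\item For every $c'>c$ there are polynomials $Q_n$ such that $Q_nf\to1$ in $\A^{-c'}$.
\end{enumerate}
\end{theo}

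\begin{proof}
(1)$\Rightarrow$(2). Point evaluations are continuous, so $f$ has no zeros. Let $E$ be $\lambda$-small, with a function $y$ as in Definition~\ref{small}. Choose an increasing function $\Theta$ such that $\Theta(x)\ge x$, $\Theta(x)/x\to\infty$ as $x\to\infty$, and $\Theta(\lambda(y))$ is integrable. The norm $\sup|g|e^{-\Theta(\lambda(\ell))}$ is continuous on each $\A^{-a}$, and hence on $\A^{-\infty}$. Therefore $Q_nf\to1$ in this norm for some polynomials $Q_n$. After discarding finitely many of them, Lemma~\ref{necessary} applies with $p=1$ and $\lambda_1=\Theta(\lambda)+1$.

By Lemma~\ref{basic}(b), we also have
$$
\int_{E^s}\log^+|f_s|\,dm\le C\lambda(s)\,m(E^s)\to0.
$$
Since $E^{1-r}\subset E^s$ for $r=e^{-s}$, \eqref{crit} follows.

(2)$\Rightarrow$(3). Choose an integer $k$ with $24c/k<c'-c$, and let $F=f^{1/k}$. Apply Proposition~\ref{inverse} to $F$, with $a=c/k$. In the space $\A^{-(c'-c)}$ we have $Fg_N\to1$, and each $g_N$ is a limit of polynomials. Let $[F^j]$ be the closure in $\A^{-c'}$ of the polynomial multiples of $F^j$. For $1\le j\le k$ we have $F^jg_N\in[F^j]$, and $F^jg_N\to F^{j-1}$ in $\A^{-c'}$. Hence $[f]=[F^k]\supset[F^{k-1}]\supset\cdots\supset[1]$.

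(3)$\Rightarrow$(1). The polynomials are dense in $\A^{-\infty}$.
\end{proof}

For bounded functions the criterion takes a simpler form, and it extends to Bergman spaces. Let $w$ be a probability measure on $[0,1)$ such that $w([r,1))>0$ for all $r<1$. For $0<p<\infty$, let $A^p_w$ be the space of analytic functions in $\DD$ with
$$
\|g\|^p=\int_{[0,1)}\int_\TT|g(r\zeta)|^p\,dm(\zeta)\,dw(r)<\infty .
$$
We attach to it the majorant $\Lambda_w(t)=1-\log w([1-t,1))$.

\begin{theo}\label{bounded}
Let $\Lambda$ be an arbitrary majorant, and let $f\in H^\infty$ be zero-free, with singular inner factor $S_\mu$. The following statements are equivalent.
\begin{enumerate}
\item The function $f$ is cyclic in $\A^{-\infty}$.
\item We have $\mu(E)=0$ for every $\Lambda$-small set $E$.
\item We have $\int_\TT\Lambda^*(|S_\nu'|)\,dm=\infty$ for every non-constant divisor $S_\nu$ of $S_\mu$.
\end{enumerate}
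If $\Lambda=\Lambda_w$ and $0<p<\infty$, they are also equivalent to the cyclicity of $f$ in $A^p_w$.
\end{theo}

\begin{proof}
Up to a constant, $-\log|f|$ is the Poisson integral of a positive measure $\mu'$ whose singular part is $\mu$. Let $E$ be small, so that $m(E)=0$, and let $r=e^{-s}$. The integral in \eqref{crit} equals
$$
-\int_\TT P_s*1_{E^{1-r}}\,d\mu'+o(1).
$$
The integrand lies in $[0,1]$, is at least a positive constant on $E$, and tends to $0$ off $E$. Hence \eqref{crit} is equivalent to (2). Theorem~\ref{main} and Proposition~\ref{measures}(a) now show that (1)--(3) are equivalent.

Let $\Lambda=\Lambda_w$. The polynomials are dense in $A^p_w$. If $pc'<1$, then $\A^{-c'}$ embeds continuously in $A^p_w$, because
$$
\int w([r,1))^{-pc'}\,dw(r)\le\int_0^1x^{-pc'}\,dx<\infty.
$$
Since $f\in\A^{-c}$ for every $c>0$, Theorem~\ref{main}(3) shows that (1) implies cyclicity in $A^p_w$. Conversely, let $Q_nf\to1$ in $A^p_w$. Integral means increase with the radius, so $\int|g_t|^p\,dm\le\|g\|^pe^{\lambda(t)-1}$ for $g\in A^p_w$. Thus Lemma~\ref{necessary} applies with $\lambda_1=\lambda$, for large $n$, and yields \eqref{crit}.
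\end{proof}

Combining these theorems with Proposition~\ref{measures}(b), we obtain the theorem of Beurling and Nikolskii with no regularity assumption.

\begin{coro}
All zero-free functions in $\A^{-\infty}$ are cyclic if and only if \eqref{BN} holds. All zero-free bounded functions are cyclic in $A^p_w$ if and only if $\Lambda_w$ satisfies \eqref{BN}.
\end{coro}

Next we return to the setting of \cite{H}. There $\Lambda$ satisfies \eqref{square}, and $t\Lambda(t)$ is non-decreasing. A $\Lambda$-bounded premeasure $\mu$ is an additive function of arcs with $\mu(I)\le Cm(I)\Lambda(m(I))$. It determines a zero-free function $f_\mu\in\A^{-\infty}$ such that $\log|f_\mu|$ is the Poisson integral of $\mu$. On a $\Lambda$-Carleson set $F$, its singular part satisfies $\mu_s(F)=\lim_{\delta\to0}\mu(F^\delta)\le0$; see \cite[Section 2]{H}.

\begin{coro}
Under the standing assumptions of \cite{H}, but without {\rm(C1)} or {\rm(C2)}, the function $f_\mu$ is cyclic in $\A^{-\infty}$ if and only if $\mu_s\equiv0$.
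\end{coro}

\begin{proof}
Sufficiency is proved in \cite[Section 4]{H} without (C1) and (C2). Let $f_\mu$ be cyclic, and let $F$ be $\Lambda$-Carleson. By Proposition~\ref{carleson}, $F$ is $\Lambda$-small. Put $\delta=1-e^{-s}$ and $k=P_s*1_{F^\delta}$. Then $\int k\,d\mu\to0$ as $s\to0$, by \eqref{crit}. For an absolute constant $c>0$, the function $\chi=k-c1_{F^\delta}$ is non-negative.

Divide $\TT$ into arcs $I$ with $\delta/2\le m(I)\le\delta$. By Harnack's inequality, the supremum and the variation of $\chi$ on $I$ are at most $C\inf_Ik$. Each component of a level set $I\cap\{\chi>x\}$ has premeasure at most $C\delta\Lambda(\delta)$. Integrating in $x$ and summing over $I$, we get
$$
\int\chi\,d\mu\le C\Lambda(\delta)\int_\TT k\,dm=C\Lambda(\delta)\,m(F^\delta)\to0.
$$
Hence $\mu_s(F)\ge0$, and therefore $\mu_s(F)=0$.
\end{proof}

We finish with two examples. The first shows that $\Lambda$-Carleson sets govern the problem well beyond \eqref{square}, and the second that they cease to do so for power majorants.

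\begin{example}
Let $\Lambda(t)=\exp(\log^\beta(e/t))$, $0<\beta<1$. Then $S_\mu$ is cyclic in $\A^{-\infty}$ if and only if $\mu$ vanishes on the $\Lambda$-Carleson sets.
\end{example}

This majorant violates \eqref{square} but satisfies \eqref{loglog}, so Proposition~\ref{carleson} and Theorem~\ref{bounded} apply.

\begin{example}
Let $\Lambda(t)=t^{-\alpha}$, $0<\alpha<1$, and let $q=\alpha/(1+\alpha)$. Then $S_\mu$ is cyclic in $\A^{-\infty}$ if and only if it has no non-constant divisor $S_\nu$ with $S_\nu'\in H^q$. There is a non-constant cyclic $S_\mu$ whose measure is supported by a $\Lambda$-Carleson set.
\end{example}

Thus the sufficient condition of \cite[Theorem 1.1]{BLM} is not necessary in the whole range considered there. Related examples concerning the condition $S_\mu'\in H^q$ were given by Ivrii and Nicolau \cite{IN}.

\medskip
{\it Construction.} Here $\Lambda^*(s)$ is comparable to $1+s^q$. By a theorem of Ahern and Clark \cite{AC}, $S_\nu'\in H^q$ if and only if $D_\nu\in L^q(\TT)$. So the first assertion follows from Theorem~\ref{bounded}.

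For the second, define $l_k$ by $2^kl_k^{1-\alpha}=k^{-1-\alpha}$, $k\ge1$. Then $l_{k+1}/l_k\le2^{-1/(1-\alpha)}<1/2$. Let $F$ be the symmetric Cantor set whose $k$-th generation consists of $2^k$ arcs of measure $l_k$, and let $\mu$ give mass $2^{-k}$ to each of these arcs. The set $F$ is $\Lambda$-Carleson, since $\sum2^kl_k^{1-\alpha}<\infty$.

Let $0\le\nu\le\mu$, $\nu\ne0$, and let $I$ be an arc of generation $k$. Its central gap has measure comparable to $l_k$, and $D_\nu\ge c\,\nu(I)l_k^{-2}$ on this gap. Since $\nu(I)^q\ge2^{k(1-q)}\nu(I)$, we obtain
$$
\int_\TT D_\nu^q\,dm\ge c\,\nu(\TT)\sum_{k\ge1}2^{k(1-q)}l_k^{1-2q}=c\,\nu(\TT)\sum_{k\ge1}\frac1k=\infty .
$$
Hence $S_\mu$ is cyclic. \hfill$\Box$

\end{document}
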